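\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\numberwithin{equation}{section}
\newcommand\mc{\mathcal}
\newcommand\mf{\mathfrak}
\newcommand\mb{\mathbb}
\newcommand{\D}{\mathrm{D}^b}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\End}{\mathcal{E}nd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Str}{Str}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Moduli Space of One-Dimensional Sheaves and Categorical $\chi$-Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

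\begin{document}
\begin{abstract}
Toda conjectured a Langlands-type duality for the Donaldson--Thomas categories of one-dimensional sheaves on a Calabi--Yau threefold, which would categorify the $\chi$-independence of Gopakumar--Vafa invariants. We prove such a duality for every smooth quasi-projective Calabi--Yau threefold, in a neighborhood of every one-cycle, when the Euler characteristics are prime to the degree. The cycle may be non-planar, reducible and non-reduced. The two ingredients are a critical chart obtained by generic projection to the plane and a flat extension of Arinkin's Poincar\'e sheaf over all plane curves of a given degree.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Hecke modifications at points make the $K$-theory of moduli spaces of stable sheaves on a surface into a module over the elliptic Hall algebra \cite{Ne}. Zhao \cite{Zh} lifted the commutator of the creation and annihilation operators to derived categories. In his formula the central charge appears as $r$ twisted copies of the diagonal, where $r$ is the rank of the sheaves.

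For sheaves of dimension one the central charge is zero. One then expects the $\mathrm{SL}_2(\mb Z)$-symmetry of the elliptic Hall algebra \cite{BS}, which exchanges Hecke operators with tautological ones, to come from Fourier--Mukai transforms between the moduli spaces. Toda \cite{To1} recently formulated this duality as a Dolbeault geometric Langlands-type conjecture for surfaces with nef anticanonical class. He also predicted it for all Calabi--Yau threefolds, with matrix factorizations in place of coherent sheaves. Since the duality changes the Euler characteristic $\chi$ of the sheaves, it would give a categorical reason for the $\chi$-independence of Gopakumar--Vafa invariants conjectured in \cite{MT}.

There are two obstacles. Curves on a threefold need not be locally planar, so Arinkin's autoduality \cite{Ar2} does not apply to them. And even on a surface, Arinkin's construction of the kernel does not reach all sheaves on a non-reduced curve. In this paper we overcome both in the absence of strictly semistable sheaves.

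\subsection{The main results}
Let $B=|\mc O_{\mb P^2}(d)|$. For $\gcd(d,\chi)=1$, let $M_{d,\chi}$ be the moduli space of stable one-dimensional sheaves on $\mb P^2_{\mb C}$ of degree $d$ and Euler characteristic $\chi$. Let $h:M_{d,\chi}\to B$ be the support morphism.

Let $X$ be a smooth quasi-projective complex threefold with a nowhere vanishing $3$-form $\Omega$, and let $H$ be an ample divisor. Let $M_{X,\chi}$ be the moduli space of compactly supported $H$-stable one-dimensional sheaves on $X$ of Euler characteristic $\chi$.

\begin{theorem}\label{main}
Let $\gamma\ne0$ be a compact effective one-cycle on $X$, and let $\chi,w$ be integers prime to $H\cdot\gamma$. There are an integer $d$ prime to $\chi w$, a point $b\in B$ and a germ $f\in R:=\mc O^{\mathrm{an}}_{B,b}$ with the following properties.
\begin{enumerate}[leftmargin=*]
\item For $c\in\{\chi,w\}$, an analytic neighborhood in $M_{X,c}$ of the locus of all sheaves with cycle $\gamma$ is isomorphic to the critical locus of $f\circ h$ in a neighborhood of $h^{-1}(b)\subset M_{d,c}$.
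\item The Poincar\'e sheaf induces an $R$-linear equivalence of categories of matrix factorizations
$$\MF(M_{d,\chi}\times_B\Spec R,\ f)\cong\MF(M_{d,w}\times_B\Spec R,\ f).$$
\end{enumerate}
\end{theorem}

The potential $f\circ h$ is a holomorphic Chern--Simons functional (Lemma \ref{CS}). We therefore take the two sides of (2) as the Donaldson--Thomas categories of $M_{X,\chi}$ and $M_{X,w}$ at $\gamma$. The statement is local on the Chow variety and global along the fibers of the Hilbert--Chow morphism. We do not glue these categories for different $\gamma$, nor compare them with the gluing constructed in \cite{HHR}.

The equivalence comes from the following global theorem.

\begin{theorem}\label{plane}
Let $d\ge5$ with $d\not\equiv2\pmod4$, and let $\chi,w$ be prime to $d$. The Poincar\'e line bundle extends to a coherent sheaf on the whole of $M_{d,\chi}\times_BM_{d,w}$, flat over both factors, which induces an equivalence
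$$\D(M_{d,\chi})\cong\D(M_{d,w}).$$
\end{theorem}

This is the duality of quasi-BPS categories conjectured in \cite{To1}, for $\mb P^2$ and these numerical data. By \cite{LMP}, the cohomology rings of $M_{d,\chi}$ and $M_{d,w}$ are not isomorphic unless $\chi\equiv\pm w\pmod d$. So we obtain $\varphi(d)/2$ derived equivalent varieties, no two of which are homotopy equivalent. Our method does not give Theorem \ref{plane} for $d\equiv2\pmod 4$. This causes no loss in Theorem \ref{main}, where we may choose $d$.

\subsection{Strategy of the proof}
The form $\Omega$ gives flat coordinates along the fibers of a generic projection $X\dashrightarrow\mb P^2$. They identify a neighborhood of $\gamma$ with an open subset of a torsor under the canonical bundle, and this leads to Theorem \ref{main}(1).

The main difficulty in Theorem \ref{plane} is flatness of the kernel. Equivalently, the transform of a high power of an ample line bundle must be a vector bundle. We reduce modulo a large prime $p$ and consider a line bundle of class $p\Theta$ on the Jacobians. In codimension one, we identify the endomorphism algebra of its transform with a direct factor of a quantization of $M_{d,\chi}$. This quantization deforms the Frobenius pushforward of the structure sheaf, so it is locally free everywhere. Once the kernel is flat, a dimension count proves the equivalence.

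\subsection{Related work}
\subsubsection{Autoduality}
Mukai's duality \cite{Mu2} was extended to integral planar curves by Arinkin \cite{Ar2}, and to reduced planar curves by Melo--Rapagnetta--Viviani \cite{MRV}. Li \cite{Li} constructed the Poincar\'e sheaf for Higgs bundles of rank two. Toda \cite{To2,To3} proved cases of the Dolbeault correspondence beyond the elliptic locus, and \cite{To1} announces the case of twisted $\mathrm{GL}_2$-Higgs bundles over the whole base. Our support estimate combines the equivariance argument of \cite{Ar1,Ar2} with a strict Severi inequality of the kind used in \cite{CL,MS}.

\subsubsection{Cohomological $\chi$-independence}
It was proved for toric del Pezzo surfaces by Maulik--Shen \cite{MS}, for local curves by Kinjo--Koseki \cite{KK}, and for symplectic surfaces in \cite{DHKSV}. The passage from a torsor under the canonical bundle to a potential on the Hitchin base is due to Kinjo--Masuda \cite{KM}. The idea of transporting $\chi$-independence along such a potential is from \cite{KK}.

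\subsubsection{Quantization in characteristic $p$}
We use the methods of \cite{BFG,BK,BMR}. Kaledin \cite{Ka} constructed vector bundles on symplectic resolutions by splitting quantizations. The relation between such splittings and Fourier--Mukai transforms over smooth spectral curves goes back to Bezrukavnikov--Braverman \cite{BB} and Travkin \cite{Tr}.

\subsection{Organization of the paper}
Section \ref{s2} collects the facts we use about compactified Jacobians. Section \ref{s3} proves flatness of the kernel, and Section \ref{s4} constructs the critical chart. Section \ref{s5} proves the two theorems.

\section{Notation and background}\label{s2}
Fix $d,\chi,w$ as in Theorem \ref{plane}. Put $M=M_{d,\chi}$, $M'=M_{d,w}$ and $g=\binom{d-1}2$. A subscript denotes base change over $B$, and $\equiv$ between classes denotes numerical equivalence. Let $\mathrm{pr},\mathrm{pr}'$ be the projections of $M\times_BM'$.

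\subsection{The moduli spaces}
The variety $M$ is smooth, irreducible and projective of dimension $d^2+1=2g+3d-1$, and has a universal sheaf $\mc E$ \cite{LP}. The morphism $h$ is flat with connected fibers of dimension $g$ \cite{MS}. The non-integral curves have codimension $d-1$ in $B$. For a line $L\subset\mb P^2$, the line bundle
$$\lambda=\det\RG(\mc E)^{-d}\otimes\det\RG(\mc E\otimes^{\mb L}\mc O_L)^{\chi}$$
is $h$-ample \cite{LP}.

Write $a\chi+a_1d=1$, and normalize $\mc E$ so that $\det\RG(\mc E)^a\otimes\det\RG(\mc E\otimes^{\mb L}\mc O_L)^{a_1}$ is trivial. Let $C$ be smooth, let $x\in C$, and let $\Theta$ be the theta class on $M_C$. Since $\det\RG(\mc E)\equiv-\Theta+\chi\,\mc E_x$, we have
\begin{equation}\label{level}
\lambda\equiv d\Theta,\qquad\mc E_x\equiv a\Theta.
\end{equation}
We write $\mc F,\lambda',a'$ for the corresponding objects for $M'$.

\subsection{The Poincar\'e sheaf}
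Let $J(C)$ be the identity component of the Picard scheme of $C\in B$. It acts on $M_C$ and $M'_C$. If $E,F$ are sheaves with cycle $C$ and one of them is a line bundle, put
$$\langle E,F\rangle=\det\RG(E\otimes F)\otimes\det\RG(\mc O_C)\otimes\det\RG(E)^{-1}\otimes\det\RG(F)^{-1}.$$
Over the locus of integral curves, $\langle\mc E,\mc F\rangle$ extends to a maximal Cohen--Macaulay sheaf, which is flat over both factors and is an invertible relative Fourier--Mukai kernel. This is the main theorem of \cite{Ar2}; see \cite[\S4]{MSY} for arbitrary degrees.

Let $\mc P$ be the direct image of this sheaf on $M\times_BM'$. As this scheme is Gorenstein, $\mc P$ is coherent and reflexive. In particular, it is determined by its restriction to the locus of pairs of line bundles on integral curves. We write $\mc P_E$ and $\mc P_F$ for its restrictions to $\{E\}\times M'_C$ and $M_C\times\{F\}$.

Let $\mc J\to B$ be the smooth stack of line bundles of multidegree zero. Let $\mc L$ be its universal line bundle, and let $t:\mc J\times_BM'\to M'$ be the action. Bimultiplicativity of the pairing and reflexivity give
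\begin{equation}\label{equiv}
t^*\mc P\cong\mc P\otimes\langle\mc E,\mc L\rangle\otimes\Lambda,\qquad\Lambda\in\Pic(\mc J\times_BM').
\end{equation}
The factor $\Lambda$ accounts for the normalization of $\mc F$. The same holds with $M$ and $M'$ exchanged.

\subsection{Curves with one node}\label{nodal}
Let $C$ be an integral curve whose only singularity is a node, with preimages $x,y$ in the normalization $\widetilde C$. Let $A=J(\widetilde C)$, and let $\Sigma\subset M_C$ be the locus of sheaves that are not line bundles. We use the following facts \cite{AK,Ar1,Ar2,EGK}.
\begin{enumerate}[leftmargin=*,label=(N\arabic*)]
\item The normalization $\nu:\widetilde M_C\to M_C$ is a bundle $\rho:\mb P(\mc O\oplus\alpha)\to A$, where $\alpha\in\Pic^0(A)$ corresponds to $\mc O_{\widetilde C}(x-y)$. Its two standard sections $\Sigma_0,\Sigma_\infty$ map isomorphically to $\Sigma$. Along $\Sigma$, the map $h$ has the \'etale local form $(u,v,z)\mapsto(uv,z)$. The class $\Theta=\lambda/d$ has degree one on the fibers of $\rho$.
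\item Fix a line bundle $F_0\in M'_C$. As $F$ runs through the other boundary $\Sigma'\subset M'_C$, the sheaf $\mc P_F\otimes\mc P_{F_0}^{-1}$ runs bijectively through the sheaves $\nu_*\Lambda$, where $\Lambda$ is a line bundle with $\Lambda\equiv-\Sigma_0$.
\item Over integral curves with at most one node, $L\mapsto\langle\mc E,L\rangle$ identifies $J$ with the scheme $\Pic^\tau(M/B)$ of numerically trivial line bundles. Moreover $\RG(M_C,\langle\mc E,L\rangle)=0$ for $L\not\cong\mc O_C$.
\end{enumerate}
The moduli spaces, the sheaf $\mc P$ and its inverse over the integral locus are defined over $\mb Q$. All the preceding statements, including reflexivity of $\mc P$, therefore persist modulo every sufficiently large prime.

\subsection{Homogeneous bundles}
Let $A$ be an abelian variety over an algebraically closed field. A bundle on $A$ is homogeneous if it is an iterated extension of elements of $\Pic^0(A)$. A complex has homogeneous cohomology sheaves if and only if its Fourier--Mukai transform has finite support \cite{Mu2}.

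By \cite[Theorem 5.8]{Mu1}, a simple bundle $V$ with $\End(V)$ homogeneous is the direct image of a line bundle under an isogeny. Such a bundle is called simple semi-homogeneous. Slopes below refer to a fixed polarization.

\begin{lemma}\label{hom}
Let $W$ be a bundle on $A$ such that $\End(W)$ is homogeneous and $\delta=c_1(W)/\rank W$ is ample. Let $W'$ be a subbundle or a quotient bundle with the same slope as $W$. Then $\mathrm{ch}(W')\equiv\rank(W')e^\delta$, and $H^{>0}(W'\otimes\beta)=0$ for all $\beta\in\Pic^0(A)$.
\end{lemma}
\begin{proof}
We first show that a saturated subsheaf $V$ of degree zero in a homogeneous bundle $V'$ is homogeneous. Take a line subbundle $\beta\subset V'$ from $\Pic^0(A)$. If $\beta\subset V$, pass to $V/\beta$. Otherwise $V$ embeds in the semistable bundle $V'/\beta$. It agrees with its saturation in codimension one, hence everywhere, because it is reflexive. In both cases we conclude by induction. The quotient $V'/V$ is then homogeneous as well.

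It follows that $W'\otimes W^\vee$ and $\End(W')$ are homogeneous. So $c_1(W')/\rank W'\equiv\delta$, and we may assume $W'=W$. Let $V\subset W$ be a nonzero saturated subsheaf of the same slope and of minimal rank. Then $V\otimes W^\vee$ is a homogeneous subbundle of $\End(W)$, so $V$ is a subbundle. It is stable and $\End(V)$ is homogeneous. By induction, $W$ is an iterated extension of simple semi-homogeneous bundles with $c_1/\rank\equiv\delta$. Both assertions hold for these.
\end{proof}

\subsection{Matrix factorizations}
Let $f$ be a function on a regular scheme $V$ with an ample line bundle, and let $V_0$ be its derived zero locus. We use the description
\begin{equation}\label{mf}
\MF(V,f)=\D(V_0)/\mathrm{Perf}(V_0)
\end{equation}
of \cite{Or,BRTV}, up to idempotent completion.

\section{Quantization and flatness of the Poincar\'e sheaf}\label{s3}
The proof of the following theorem occupies this section and is completed in Section \ref{s34}.
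\begin{theorem}\label{flat}
The sheaf $\mc P$ is flat over $M$ and over $M'$.
\end{theorem}

Fix a line $L$, and put $b_0=[dL]\in B$ and $\mc V_k=\mathrm{pr}_*(\mc P\otimes\lambda'^k)$. We have $g-1=d(d-3)/2$. Since $d\not\equiv2\pmod4$, the integer $w+g-1$ is prime to $d$. By Dirichlet's theorem, there are infinitely many odd primes $p$ with
\begin{equation}\label{prime}
p(w+g-1)\equiv\chi\pmod d.
\end{equation}
For these primes $\chi+g-1\equiv pw\pmod d$, because $d$ divides $2(g-1)$. Hence there are integers $n,k$ with
\begin{equation}\label{nk}
nd+pa(w+g-1)=1,\qquad kd+a'(\chi+g-1)=p.
\end{equation}
If $E,F$ are line bundles, then \eqref{level} gives $\mc P_F\equiv a(w+g-1)\Theta$ and $\mc P_E\equiv a'(\chi+g-1)\Theta$.

\begin{proposition}\label{modp}
For all large $p$ satisfying \eqref{prime}, the sheaf $\mc V_k$ on $M\otimes\overline{\mb F}_p$ is locally free along $h^{-1}(b_0)$.
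\end{proposition}

Until this proposition is proved, we work over $\overline{\mb F}_p$. We identify varieties defined over $\mb F_p$ with their Frobenius twists.

\subsection{The quantization}
Replace $B$ by the open set of curves that miss a fixed point outside $L$. This is the vector space $\bigoplus_{i=1}^dH^0(\mb P^1,\mc O(i))$, with origin $b_0$. Write $\mc O(1)=\omega_{\mb P^1}(D)$, where $D=\{0,1,\infty\}$. Now $M$ is the moduli space of stable Higgs bundles $(V,\phi:V\to V\otimes\omega(D))$ of rank $d$.

Let $\mb G_m$ scale $\phi$ and the coordinate $\epsilon$ on $\mb A^1$. Since $h$ is proper, every nonempty closed invariant subset of $M\times\mb A^1$ meets $\{\epsilon=0\}$.

Put $\overline G=\mathrm{GL}_d^3/\mb G_m$ and $\mf c=\mathrm{Lie}(\overline G)^*/\!\!/\overline G$. The characteristic polynomials of the three residues give a smooth map $B\to\mf c$ of relative dimension $g$.

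\begin{proposition}\label{quant}
There are $\mb G_m$-equivariant vector bundles $\mc A_0,\mc A_1,\mc U$ on $M\times\mb A^1$, where the $\mc A_i$ are algebras and $\mc U$ is an $(\mc A_1,\mc A_0)$-bimodule, and finite flat morphisms of smooth connected varieties
$$\Op\to Z\to B\times\mb A^1,$$
with the following properties.
\begin{enumerate}[leftmargin=*]
\item At $\epsilon=0$ we have $\mc A_i=\Fr_*\mc O_M$ and $\mc U=\Fr_*\lambda^n$. The map $\Op\to Z$ becomes the relative Frobenius of $B\to\mf c$, so it has degree $p^g$.
\item The ring $\mc O(Z)$ acts centrally on $\mc A_0,\mc A_1,\mc U$, and $\mc O(\Op)=\Gamma(\mc A_0)$.
\item The map $Z\to B\times\mb A^1$ is \'etale at some point $z_0$ over $(b_0,1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use quantum Hamiltonian reduction as in \cite{BFG}. Choose $m$ such that $V(m)$ is globally generated for all $(V,\phi)\in M$, and put $r=h^0(V(m))$. Let $Y$ be the smooth variety of all bundles $V$ of the given rank and degree with $V(m)$ globally generated, equipped with a basis of $H^0(V(m))$ and a trivialization of $V|_D$. The group $G=(\mathrm{GL}_r\times\mathrm{GL}_d^3)/\mb G_m$ acts on $Y$.

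Let $\mu:T^*Y\to\mf{gl}_r^*$ be the moment map, and let $Y^s\subset\mu^{-1}(0)$ be the locus of stable Higgs bundles. Then $Y^s\to M$ is a principal $G$-bundle, and $\mu$ is smooth along $Y^s$.

The line bundle $\lambda$ comes from an equivariant line bundle on $Y$. So does the canonical bundle $\omega$ of $[Y/\mathrm{GL}_r]$. Put $\mc L_0=\omega^{(p+1)/2}$ and $\mc L_1=\mc L_0\otimes\lambda^n$. Let $\mc D_{ij}$ be the Rees module of crystalline differential operators from $\mc L_j$ to $\mc L_i$. It is a vector bundle over its $p$-center, which is the structure sheaf of $T^*Y\times\mb A^1$.

The quotient $\mc N_{ij}=\mc D_{ij}/\mc D_{ij}\mf{gl}_r$ restricts to a coherent sheaf on $Y^s\times\mb A^1$. It has no $\epsilon$-torsion, because $\mu$ is given by a regular sequence, and
$$\mc N_{ij}/\epsilon=\Fr_*\big((\mc L_i\otimes\mc L_j^{-1})|_{Y^s}\big).$$
The Frobenius kernel $G_1$ acts freely on $Y^s$, so $H^1(G_1,\mc N_{ij}/\epsilon)=0$. By Nakayama's lemma, the coherent sheaf $H^1(G_1,\mc N_{ij})$ vanishes near $\epsilon=0$. Thus $G_1$-invariants commute with reduction modulo $\epsilon$.

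The sheaf $\mc N_{ij}^{G_1}$ descends to $M\times\mb A^1$. There it is a flat deformation of $\Fr_*\lambda^{n(i-j)}$, which is locally free since $M$ is smooth. By equivariance it is locally free everywhere. We take $(i,j)=(0,0),(1,1),(1,0)$ to define $\mc A_0,\mc A_1,\mc U$.

The Rees algebra of $U(\mathrm{Lie}\,\overline G)^{\overline G}$ is $\mc O(\mf c\times\mb A^1)$. It acts centrally, since $G_1$-invariants commute with the Lie algebra. Its relation with the $p$-center is the map $\mf c\times\mb A^1\to\mf c$ induced by $x\mapsto x^p-\epsilon^{p-1}x$ on the Cartan subalgebra, in the $\rho$-shifted Harish-Chandra coordinates \cite[\S3.1]{BMR}. Using this map, define
$$Z=B\times_{\mf c}(\mf c\times\mb A^1).$$
For $\epsilon=1$, the map is a Weyl-equivariant automorphism of the formal neighborhood of $x=0$. This gives (3).

Finally, $\mc D_{00}$ is the reduction modulo $p$ of the critically twisted differential operators. In characteristic zero, the Feigin--Frenkel center \cite{FF} at a point $y\notin D$ gives commuting critically twisted differential operators on $[Y/\mathrm{GL}_r]$. Their symbols are the Taylor coefficients at $y$ of the characteristic polynomial of $\phi$ \cite[\S\S2--3]{BD}. They are $\overline G$-invariant, because modifications at $y$ commute with changes of the trivialization at $D$.

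Choose finitely many of these operators, defined over $\mb Q$, whose symbols are coordinates on $B$, and reduce them modulo $p$. Since $\Gamma(\mc A_0)/\epsilon$ embeds in $\Gamma(\mc O_M)=\mc O(B)$, the graded algebra $\Gamma(\mc A_0)$ is the polynomial ring in these operators and $\epsilon$. Let $\Op$ be its spectrum. The map $\Op\to Z$ is as stated at $\epsilon=0$. It is finite by the graded Nakayama lemma, and flat because both varieties are smooth of the same dimension.
\end{proof}

\subsection{The quantization in codimension one}
Let $B^\circ\subset B$ consist of the integral curves which are smooth, or whose only singularity is one node not lying over $D$. Its complement has codimension at least two. We view $\mc A_i$ as sheaves on $M_Z$ and $\mc U$ as a sheaf on $M_\Op$.

\begin{lemma}\label{good}
There is an open subset $U_0\subset B^\circ$, with complement of codimension at least two in $B$, over which the following hold at $\epsilon=1$.
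\begin{enumerate}[leftmargin=*]
\item The algebra $\mc A_1$ is Azumaya of rank $p^{2g}$ on $M_Z$. The sheaf $\mc U$ is a vector bundle on $M_\Op$ which splits it, and $c_1(\mc U)/p^g\equiv n\lambda/p$ on the fibers.
\end{enumerate}
Let $z$ be a geometric point of $Z$ over $C\in U_0$, let $\mc A_z$ be the fiber of $\mc A_1$, and let $F_0\in M'_C$ be a line bundle.
\begin{enumerate}[leftmargin=*,resume]
\item We have $\RG(M_C,\mc A_z\otimes\mc P_F\otimes\mc P_{F_0}^{-1})=0$ for all but finitely many $F\in M'_C$.
\item If $C$ is nodal, then $\mc A_z|_\Sigma$ is homogeneous, and $H^1(\ell,\nu^*\mc A_z)=0$ for every fiber $\ell$ of $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to find an invariant open neighborhood of $B^\circ\times\{0\}$ in $B^\circ\times\mb A^1$ on which the assertions hold for $\epsilon\ne0$. Indeed, its complement in $B\times\mb A^1$ is a cone whose section at $\epsilon=0$ has codimension at least two. The same is then true of its section at $\epsilon=1$. As $h$ is proper, we may check open conditions at the points over $B^\circ\times\{0\}$.

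(1) Over $B^\circ$ the residues of $\phi$ are regular elements. The group $\overline G$ acts freely on the symplectic variety $Y^s/\mathrm{GL}_r$, with the residues as moment map. Hence $M\to\mf c$ is smooth over $B^\circ$, with symplectic fibers of dimension $2g$. So $\mc A_i$ and $\mc U$ are locally free of rank $p^{2g}$ on $M_Z$ near $\epsilon=0$.

At $\epsilon=0$, the fibers of $\mc A_i$ are truncated polynomial rings in $2g$ variables, and $\epsilon^{-1}[\ ,\ ]$ induces a nondegenerate Poisson bracket on them. Such a ring has no proper nonzero Poisson ideal, since a Poisson ideal is stable under all partial derivatives. Consider a valuation ring with algebraically closed fraction field, centered at such a point, in which $\epsilon\ne0$. A nonzero two-sided ideal of the generic fiber of $\mc A_i$ gives, after saturation and reduction, a nonzero Poisson ideal. So the generic fiber is a matrix algebra. Thus the closure of the non-Azumaya locus in $\{\epsilon\ne0\}$ contains no point over $B^\circ\times\{0\}$.

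Next, $\mc O_{M_\Op}\to\mc A_0$ is injective on the fibers over the points of $M_Z$ near $\epsilon=0$. At $\epsilon=0$ this is clear where $h$ is smooth. Along $\Sigma$ it follows from (N1), since $(uv)^{p-1}\notin(u^p,v^p)$.

For $\epsilon\ne0$ we thus have a commutative Gorenstein Artin algebra of dimension $p^g$ acting faithfully on a vector space of dimension $p^g$. A faithful module over such an algebra has a free summand, so this module is free. Hence every module over the fiber of $\mc A_0$ is free over the fiber of $\mc O_{M_\Op}$. Therefore $\mc U$ is locally free of rank $p^g$ on $M_\Op$, and it splits $\mc A_1$.

For a smooth curve and $\epsilon=0$, the fiber of $\mc U$ is the Frobenius pushforward of $\lambda^n$ on the Jacobian. Its first Chern class is $p^{g-1}n\lambda$. The formula for $c_1$ follows, because $\Op$ is irreducible and numerical triviality is an open and closed condition.

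(2), (3) It suffices to prove these for the vector bundle $\mc A_1$ on $M\times\mb A^1$, since it is flat over $Z$. For this bundle they are open conditions, on $B^\circ\times\mb A^1$ and on its closed nodal locus respectively. So we check them for $\Fr_*\mc O_M$.

Let $\iota:T\to M$ be one of $M_C,\widetilde M_C,\Sigma,\ell$. By flat base change, $\iota^*\Fr_*\mc O_M$ is filtered by the Frobenius pushforwards on $T$ of the truncated symmetric powers of the conormal bundle. For $M_C$ the conormal bundle is trivial. By (N1), for $\widetilde M_C$ it is an extension built from trivial bundles and $\mc O(\Sigma_0+\Sigma_\infty)$. Hence for $\ell$ it is built from $\mc O$ and $\mc O(2)$, and for $\Sigma$ from numerically trivial line bundles. We also have
$$\RG(T,\Fr_*\mc G\otimes\Lambda)=\RG(T,\mc G\otimes\Lambda^p)$$
for a line bundle $\Lambda$. This proves (3).

If $F$ is a line bundle, (N3) shows that the complex in (2) vanishes unless $F\otimes F_0^{-1}$ lies in the finite group $J(C)[p]$. If $F\in\Sigma'$, then by (N2) the complex is filtered by the complexes
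$$\RG\big(\widetilde M_C,\Lambda^p(j\Sigma_0+j\Sigma_\infty)\big),\qquad0\le j<p.$$
The direct images of these line bundles on $A$ are homogeneous, and varying $F$ twists them by the $p$-th power of an element of $\Pic^0(A)$. So they are acyclic for all but finitely many $F$.
\end{proof}

\subsection{The splitting bundle and its transform}
Let $\widehat R=\widehat{\mc O}_{B,b_0}$, and let $U\subset\Spec\widehat R$ be the preimage of $U_0$. Set $\epsilon=1$. By Proposition \ref{quant}(3), the point $z_0$ singles out a component $\Spec\widehat R$ of $Z_{\widehat R}$. The corresponding direct factor $\mc A$ of $\mc A_1$ is a \emph{vector bundle on all of} $M_{\widehat R}$. It is an Azumaya algebra over $M_U$.

\begin{lemma}\label{split}
There is a vector bundle $\mc W$ on $M_U$ with $\End(\mc W)\cong\mc A$ and with $c_1(\mc W)/p^g\equiv n\lambda/p$ on the fibers.
\end{lemma}
\begin{proof}
Let $\mc C\to B$ be the universal curve. The scheme $\mc C_{\widehat R}$ is regular. An Azumaya algebra on it splits on the closed fiber, which is a curve over an algebraically closed field. The splitting lifts to all orders because coherent $H^2$ vanishes, and it algebraizes. By Gabber's theorem and purity of the Brauer group \cite{Ce}, we get
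\begin{equation}\label{br}
H^2(\mc C_U,\mb G_m)=0,\qquad H^2(U,\mb G_m)=0.
\end{equation}
By the Leray spectral sequence, $H^1(U,\Pic_{\mc C/B})$ embeds in the kernel of $H^3(U,\mb G_m)\to H^3(\mc C_U,\mb G_m)$. The curve has a finite flat multisection of degree $d$. So this kernel is killed by $d$, and $H^1(U,J)$ is killed by $d^2$.

Consider the splitting bundles of $\mc A$ with the given numerical class, up to line bundles from the base. By Lemma \ref{good}(1) and (N3), the associated fppf sheaf on $U$ is a $J$-torsor. The map $\mc W\mapsto\det\mc W\otimes\lambda^{-np^{g-1}}$ trivializes its $p^g$-th multiple. Since $p\nmid d$, the torsor is trivial. By the second equality in \eqref{br}, a section is represented by a vector bundle.
\end{proof}

\begin{lemma}\label{line}
The complex $\mc Y=\mathrm R\mathrm{pr}'_*(\mc P\otimes\mc W)$ is a line bundle on $M'_U$, and $\mc Y^{-1}\equiv\lambda'^k$ on the fibers.
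\end{lemma}
\begin{proof}
Let $C$ be a geometric point of $U$, let $F_0\in M'_C$ be a line bundle, and put $W=\mc W|_{M_C}\otimes\mc P_{F_0}$. By \eqref{nk},
$$c_1(W)/p^g\equiv\Theta/p.$$

Suppose that $C$ is smooth. Then $\End(W)$ is homogeneous by Lemma \ref{good}(2). By Lemma \ref{hom}, $W$ has no higher cohomology and $\mathrm{ch}(W)\equiv p^ge^{\Theta/p}$. So $\mc Y$ is a line bundle over $C$. The Fourier transform of $p^ge^{\Theta/p}$ is $e^{-p\Theta}$. Hence $\mc Y^{-1}\otimes\mc P_E\equiv p\Theta$, and $\mc Y^{-1}\equiv\lambda'^k$ by \eqref{nk}.

Suppose that $C$ is nodal. By Lemma \ref{good}(3), the degrees of the summands of $\nu^*W|_\ell$ differ by at most one. Their average is $1/p$, so they are $0$ and $1$. This gives an exact sequence of vector bundles
$$0\to\rho^*W_1(\Sigma_0)\to\nu^*W\to\rho^*W_0\to0.$$
By Lemma \ref{good}(2) and (N2), the bundle
$$\rho_*\big(\nu^*\End(W)(-\Sigma_0)\big)=W_0^\vee\otimes W_1$$
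is homogeneous. Thus $W_0$ and $W_1$ have the same slope. Apply Lemma \ref{hom} to $W|_\Sigma$. It shows that $W_0\otimes\beta$ and $W_1\otimes\beta$ have no higher cohomology for any $\beta\in\Pic^0(A)$.

By (N2), the derived fiber of $\mc Y$ at a point of $\Sigma'$ has the form $\RG(A,W_1\otimes\beta)$. So it lies in degree zero. The sequence
$$0\to W\to\nu_*\nu^*W\to W|_\Sigma\to0$$
shows that the derived fiber at the line bundle $F_0$ lies in degrees $0$ and $1$.

Therefore $\mc Y$ is locally a complex $\mc O^{s+1}\to\mc O^s$. Every component of the locus where this map is not surjective has codimension at most two. This locus is proper over $U$, lies over the nodal divisor, and avoids $\Sigma'$. If it is nonempty, then for the geometric generic nodal curve $C$, the group $J(C)$ contains a complete subvariety of dimension $g-1$. This is a finite multisection of the $\mb G_m$-torsor $J(C)\to A$. Taking norms, we find that $\mc O_{\widetilde C}(x-y)$ is torsion.

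We show that it is not. Over an extension of the ground field, take an elliptic curve with two points whose difference is not torsion, and glue these points. The resulting curve has arithmetic genus two, so it has an embedding of degree $d\ge5$. A generic projection to the plane is birational and is an isomorphism over the image of the node. The space of integral plane curves of degree $d$ with a marked node is irreducible. If $\mc O(x-y)$ were torsion generically, it would be torsion on the partial normalization of every such curve, hence on our elliptic curve. This is a contradiction.
\end{proof}

\subsection{Proof of flatness}\label{s34}
\begin{proof}[Proof of Proposition \ref{modp}]
By Lemma \ref{line}, (N3) and \eqref{br}, we have $\mc Y^{-1}\cong\lambda'^k\otimes\langle\sigma,\mc F\rangle$ for a line bundle $\sigma$ of degree zero on $\mc C_U$. It extends to the regular scheme $\mc C_{\widehat R}$. The closed fiber $dL$ is irreducible, so $\sigma$ is numerically trivial there. Hence tensoring by $\sigma$ preserves stability and defines an automorphism $t_\sigma$ of $M_{\widehat R}$.

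The kernel $\mc P$ is invertible over $U$. Fourier inversion and Grothendieck duality give $\mc W^\vee\cong\mathrm{pr}_*(\mc P\otimes\mc Y^{-1})$. By \eqref{equiv}, this is $t_\sigma^*\mc V_k$ up to a line bundle. Therefore
$$\End(t_\sigma^*\mc V_k)\cong\mc A^{\mathrm{op}}\quad\text{on }M_U.$$
Both sides are reflexive on $M_{\widehat R}$, and the complement of $M_U$ has codimension at least two. So $\End(\mc V_k)$ is locally free on $M_{\widehat R}$. A reflexive module over a regular local ring whose endomorphism module is free is itself free \cite[Theorem 4.4]{AG}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
We return to the complete linear system. Spread $\mc P$ out to a flat sheaf over some $\mb Z[1/N]$. By Serre vanishing, for all large $k$ the formation of $\mc V_k$ commutes with reduction modulo every prime. The integer $k$ in \eqref{nk} tends to infinity with $p$. By Proposition \ref{modp} and properness of $h^{-1}(b_0)$, the sheaf $\mc V_k$ in characteristic zero is locally free along $h^{-1}(b_0)$ for infinitely many $k$.

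Let $s$ be a section of $\lambda'^m$, defined locally over $B$. Infinitely many of these $k$ lie in one class $k_0$ modulo $m$. The direct image of $\mc P\otimes\lambda'^{k_0}$ from the relatively affine open set $\{s\ne0\}$ is the colimit of the corresponding $\mc V_k$. Hence $\mc P$ is flat over $M$ at all points over $b_0$.

The image in $B$ of the non-flat locus is closed. It is $\mathrm{SL}_3$-invariant, since $\mc P$ is invariant up to line bundles. If it were nonempty, it would contain the unique closed orbit, which is the orbit of $b_0$. So $\mc P$ is flat over $M$, and by symmetry over $M'$.
\end{proof}

\section{The critical chart}\label{s4}
Let $X,\Omega,H,\gamma,\chi,w$ be as in Theorem \ref{main}, and let $C$ be the support of $\gamma$. We work in the analytic topology and write $K$ for the canonical bundle of $\mb P^2$.

\subsection{Generic projection}
Choose a large $m$ prime to $\chi w$ such that $d=mH\cdot\gamma\not\equiv2\pmod4$. If $H\cdot\gamma$ is odd, we take $m$ odd. Otherwise $\chi$ and $w$ are odd, and we take $m$ even. (If $H\cdot\gamma=1$, we first twist by $H$ to make $\chi$ and $w$ nonzero, or equivalently replace them by nonzero integers.)

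Embed $X$ by $mH$, and let $\pi:X\dashrightarrow\mb P^2$ be a generic linear projection. Failure to be submersive at a given point is a condition of codimension two on the center. So $\pi$ is defined and submersive along $C$. Moreover $C\to C':=\pi(C)$ is finite and birational. Put $b=\pi_*\gamma\in B$.

The total space of $K$ has a volume form, the differential of the tautological $2$-form. Holomorphic $2$-forms on a surface are closed, so this volume form is invariant under translations by local sections. It therefore defines a volume form $\Omega_T$ on every $K$-torsor $T$.

\begin{lemma}\label{torsor}
There are an open neighborhood $S\subset\mb P^2$ of $C'$, a $K$-torsor $\pi:T\to S$, and an open embedding $j$ over $S$ of a neighborhood of $C\subset X$ into $T$, such that $j^*\Omega_T=\Omega$. Every compact curve in $T$ lying over $C'$ is contained in $j(C)$.
\end{lemma}
\begin{proof}
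On germs along $C$ there is an exact sequence
$$0\to\pi^{-1}K\to\pi^*K\xrightarrow{\ \mathrm d\ }K_X\to0.$$
Thus the local primitives $\omega\in\pi^*K$ of $\Omega$ form a $\pi^{-1}K$-torsor on $C$. Push this sheaf forward to $C'$.

At each of the finitely many $y\in C'$ with several preimages $x$, choose germs of primitives $\omega_x$ with distinct values $\omega_x(x)\in K_y$. Keep only the sections whose germ at $y$ is $(\omega_x+\pi^*\kappa)_x$ for a single germ $\kappa$ of $K$. They form a torsor under the sheaf of germs of $K$ along $C'$. As $C'$ is compact, it extends to a torsor $T$ on a neighborhood $S$.

The local primitives glue to a map $j$ with $j^*\Omega_T=\Omega$. It is a local isomorphism which is injective on the compact set $C$, so it is an open embedding near $C$.

Over the normalization of a component of $C'$, the torsor $T$ has a section given by $j(C)$. So it becomes the total space of a negative line bundle, whose only compact curve is the zero section.
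\end{proof}

\subsection{The potential}
Let $\eta\in A^{0,1}(S,K)$ represent the class of $T$. Let $\psi$ be a smooth function with compact support in $S$ which equals $1$ near $C'$. Let $P_0$ be an equation of $b$. For a polynomial $P$ near $P_0$, put
\begin{equation}\label{pot}
f(P)=\int_S\eta\wedge\bar\partial\psi\cdot\log(P/P_0).
\end{equation}
By Stokes' theorem this is unchanged when $P$ is rescaled. So it is a holomorphic function on a neighborhood $B'$ of $b$. The next proposition is an analytic version of the construction of \cite{KM}.

\begin{proposition}\label{chart}
Let $c\in\{\chi,w\}$. After shrinking $B'$, the analytic space $\Crit(f\circ h)\subset h^{-1}(B')\subset M_{d,c}$ is isomorphic to an open subset of $M_{X,c}$. Its points over $b$ are exactly the sheaves with cycle $\gamma$.
\end{proposition}
\begin{proof}
The fiberwise affine functions on $T$ form an extension
$$0\to\mc O\to\mc Q\to K^{-1}\to0$$
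with class $\pm\eta$. A compactly supported coherent sheaf $F$ on $T$ is the same as a compactly supported sheaf $G=\pi_*F$ together with a retraction $\mc Q\otimes G\to G$ of $G\to\mc Q\otimes G$. The same holds in families.

The sheaf $F$ is stable if and only if $G$ is. One direction is clear. For the other, let $G_1\subset G$ be the first step of the Harder--Narasimhan filtration. The map $\mc Q\otimes G_1\to G/G_1$ factors through $G_1\otimes K^{-1}$, so it vanishes by comparison of slopes. Thus $G_1$ comes from a subsheaf of $F$. If $F$ is stable, then $G$ is semistable, and it is stable because $\gcd(d,c)=1$.

For stable $G$ we have $\Hom(G,G\otimes K)=0$ and $\Ext^2(G,G\otimes K)=\mb C$. Hence the spaces $\Ext^1(G,G\otimes K)$ form a vector bundle compatible with base change. By Serre duality it is the cotangent bundle of $M_{d,c}$. A retraction exists in a family exactly when the section $\eta\cdot\mathrm{id}$ of this bundle vanishes, and it is then unique. So the moduli space of stable sheaves on $T$ is the zero locus of the $1$-form
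\begin{equation}\label{form}
v\mapsto\int_S\eta\wedge\mathrm{tr}(v),\qquad\mathrm{tr}:\Ext^1(G,G)\to H^1_c(S,\mc O).
\end{equation}

The trace is the differential of the determinant. The determinant of $G$ is $\mc O(d)$, trivialized away from the support by its equation $P$. Hence $\mathrm{tr}(v)$ is represented by $\pm\bar\partial\psi\cdot\dot P/P$, where $\dot P=\mathrm dh(v)$. So \eqref{form} is $\pm\mathrm d(f\circ h)$.

By Lemma \ref{torsor}, the sheaves on $T$ over $b$ are exactly those with cycle $j(\gamma)$. Since $h$ is proper, after shrinking $B'$ all the sheaves in $\Crit(f\circ h)$ are supported in the image of $j$. Finally $\pi^*\mc O(1)=\mc O(mH)$, so the two notions of stability agree.
\end{proof}

\subsection{Comparison with the Chern--Simons functional}
The following lemma explains the choice of potential and is not needed for the equivalence. Let $\nabla_u$ be a formal family of $\bar\partial$-superconnections on $T$ with compactly supported curvature. Its holomorphic Chern--Simons functional is the primitive of
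\begin{equation}\label{cs}
\int_T\Omega_T\wedge\Str(\mathrm d_u\nabla_u\cdot\nabla_u^2);
\end{equation}
compare \cite{Th}. Let $\widehat{\mc O}$ be the completed local ring of $M_{d,c}$ at a critical point $G$, and let $I$ be the ideal of $\Crit(f\circ h)$.

\begin{lemma}\label{CS}
There is such a family over $\widehat{\mc O}$ which is flat modulo $I$, represents the universal sheaf modulo $I$, and has Chern--Simons functional a nonzero multiple of $f\circ h$.
\end{lemma}
\begin{proof}
Let $(E,\delta)$ be the Dolbeault complex of a locally free resolution of $G$. It is contractible away from a compact set. So the universal deformation of $G$ is given by a flat superconnection $\delta_u=\delta+a_u$ with $a_u$ compactly supported.

Choose a smooth section of $T$ such that the resulting $K$-valued fiber coordinate $z$ satisfies $\bar\partial z=\eta$. The universal retraction is a $K$-valued operator $\zeta$ of degree zero on $E$ with $[\delta_u,\zeta]=\eta$ modulo $I$. Lift it to $\widehat{\mc O}$ so that $\varrho=\eta-[\delta_u,\zeta]$ has compact support. Modulo $I$, the cone of
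$$z-\zeta:\pi^*(E\otimes K^{-1})\to\pi^*E$$
resolves the universal sheaf on $T$.

For large $|z|$ put $\xi=(z-\zeta)^{-1}\varrho$. Let $\tau(|z|)$ be a cutoff function which vanishes where $z-\zeta$ is not invertible and equals $1$ near infinity. Replace $\delta_u$ on the source by $\delta_u+\tau\xi$. This changes nothing modulo $I$, and the cone becomes flat where $\tau=1$. So its curvature is compactly supported. The only nonzero diagonal block of the curvature is $\bar\partial\tau\wedge\xi+(\tau^2-\tau)\xi^2$, and only $\bar\partial\tau$ contains $\mathrm d\bar z$.

Since $\xi=\varrho/z+O(z^{-2})$, integration along the fibers turns \eqref{cs} into
$$\pm2\pi i\int_S\Str(\mathrm d_ua_u\cdot\varrho)=\pm2\pi i\int_S\eta\wedge\Str(\mathrm d_ua_u).$$
The equality uses Stokes' theorem and $[\delta_u,\mathrm d_ua_u]=0$. The last integral is \eqref{form}.
\end{proof}

\section{The main theorem}\label{s5}

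\subsection{The support estimate}
By Theorem \ref{flat}, the functor $\Phi:\D(M)\to\D(M')$ with kernel $\mc P$ sends $\mc O_E$ to the nonzero sheaf $\mc P_E$. Consider the closed set
$$\Xi=\{(E_1,E_2):\ \Ext^*_{M'}(\mc P_{E_1},\mc P_{E_2})\ne0\}\subset M\times_BM.$$

\begin{proposition}\label{support}
The part of $\Xi$ lying over non-integral curves has dimension less than $\dim M$.
\end{proposition}
\begin{proof}
Let $C=\sum n_iC_i$, where $C_i$ has degree $d_i$ and geometric genus $g_i$. Put $J=J(C)$, and let $(E_1,E_2)\in\Xi_C$. The fiber $M'_C$ is cut out by a regular sequence from the base. The Koszul spectral sequence therefore shows that $V=\Ext^q_{M'_C}(\mc P_{E_1},\mc P_{E_2})$ is nonzero for some $q$.

Apply the automorphism $(L,F)\mapsto(L,F\otimes L)$ of $J\times M'_C$ to the relative $\Ext$ sheaf over $J$. The factor $\Lambda$ in \eqref{equiv} cancels, and we get
$$V\otimes\mc O_J\cong V\otimes\langle E_2,\mc L\rangle\otimes\langle E_1,\mc L\rangle^{-1}.$$
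Taking determinants, $\langle E_2,\mc L\rangle\otimes\langle E_1,\mc L\rangle^{-1}$ is torsion in $\Pic(J)$.

The group $J$ surjects onto $A=\prod J(\widetilde C_i)$ with connected affine kernel. So the kernel of $\Pic^0(A)\to\Pic(J)$ is finitely generated. For any $E\in M_C$, the class $[E]-\sum n_i[\mc O_{\widetilde C_i}]$ is zero-dimensional. Hence replacing $E$ by $E\otimes L$ multiplies $\langle E,\mc L\rangle$ by the pullback of the element $(n_iL|_{\widetilde C_i})_i$ of $\Pic^0(A)$.

It follows that for any pair $(E_1,E_2)$, the closed set $\{L\in J:(E_1,E_2\otimes L)\in\Xi\}$ has countable image in $A$. This image is constructible, hence finite. So the set has codimension at least $\sum g_i$ in $J$. Computing in two ways the dimension of the preimage of $\Xi_C$ under the action map $J\times M_C\times M_C\to M_C\times M_C$, we obtain
$$\dim\Xi_C\le2g-\sum g_i.$$

Integral plane curves of degree $d_i$ and geometric genus $g_i$ form a family of dimension at most $3d_i+g_i-1$ \cite{Ha}. So over the stratum of curves of the type of $C$, the dimension of $\Xi$ is at most $2g+\sum(3d_i-1)$. This is less than $2g+3d-1=\dim M$ unless $C$ is integral.
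\end{proof}

\subsection{The proofs of Theorems \ref{plane} and \ref{main}}
\begin{proof}[Proof of Theorem \ref{plane}]
Put $e=\dim M=\dim M'$. Let $\mc K\in\D(M\times M)$ be the kernel of $\Phi^L\Phi$, where $\Phi^L$ is the left adjoint. Its derived fibers are dual to the complexes $\mathrm{RHom}_{M'}(\mc P_{E_1},\mc P_{E_2})$. Since the $\mc P_E$ are sheaves, $\mc K$ has Tor-amplitude in $[-e,0]$.

The counit $\mc K\to\mc O_\Delta$ is surjective on $\mc H^0$, because $\mc P_E\ne0$ for every $E$. Hence its cone has Tor-amplitude in $[-e-1,-1]$. By the intersection theorem \cite[\S5]{BM}, every component of the support of the cone has dimension at least $e$.

By Arinkin's theorem, this support lies over the non-integral curves. It is contained in $\Xi$, so it is empty by Proposition \ref{support}. Thus $\Phi$ is fully faithful.

The canonical bundle of $M'$ is trivial on the fibers over integral curves \cite{Ar1}. The remaining fibers have codimension at least two, so it is pulled back from $B$. Hence $\mc P_E\otimes\omega_{M'}\cong\mc P_E$ for all $E$, and $\Phi$ is an equivalence by \cite[Theorem 1.1]{Br}.
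\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $d,b,f$ from Section \ref{s4}. Assertion (1) is Proposition \ref{chart}.

The equivalence $\Phi$ is given by a kernel on the fiber product, so it is linear over $\mathrm{Perf}(B)$. It therefore induces equivalences of the categories of quasi-coherent complexes after any derived base change, and these preserve perfect complexes. Apply this to $R$ and to the Koszul algebra $R_0$ of $f\in R$.

The schemes $M_R$ and $M'_R$ are regular. So a complex on $M_{R_0}$ or $M'_{R_0}$ is bounded and coherent exactly when its direct image on $M_R$ or $M'_R$ is perfect. The equivalences commute with these direct images. We obtain $\D(M_{R_0})\cong\D(M'_{R_0})$, compatibly with the subcategories of perfect complexes. Assertion (2) now follows from \eqref{mf}.
\end{proof}

\begin{thebibliography}{DHKSV}
\bibitem[AK]{AK} A. Altman and S. Kleiman, \emph{The presentation functor and the compactified Jacobian}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
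\bibitem[Ar1]{Ar1} D. Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. 18 (2011).
\bibitem[Ar2]{Ar2} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).
\bibitem[AG]{AG} M. Auslander and O. Goldman, \emph{Maximal orders}, Trans. Amer. Math. Soc. 97 (1960).
\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.
\bibitem[BB]{BB} R. Bezrukavnikov and A. Braverman, \emph{Geometric Langlands correspondence for D-modules in prime characteristic: the GL(n) case}, Pure Appl. Math. Q. 3 (2007).
\bibitem[BFG]{BFG} R. Bezrukavnikov, M. Finkelberg and V. Ginzburg, \emph{Cherednik algebras and Hilbert schemes in characteristic $p$}, Represent. Theory 10 (2006).
\bibitem[BK]{BK} R. Bezrukavnikov and D. Kaledin, \emph{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. 21 (2008).
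\bibitem[BMR]{BMR} R. Bezrukavnikov, I. Mirkovi\'c and D. Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008).
\bibitem[BRTV]{BRTV} A. Blanc, M. Robalo, B. To\"en and G. Vezzosi, \emph{Motivic realizations of singularity categories and vanishing cycles}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem[Br]{Br} T. Bridgeland, \emph{Equivalences of triangulated categories and Fourier--Mukai transforms}, Bull. London Math. Soc. 31 (1999).
\bibitem[BM]{BM} T. Bridgeland and A. Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. 11 (2002).
\bibitem[BS]{BS} I. Burban and O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. 161 (2012).
\bibitem[Ce]{Ce} K. \v Cesnavi\v cius, \emph{Purity for the Brauer group}, Duke Math. J. 168 (2019).
\bibitem[CL]{CL} P.-H. Chaudouard and G. Laumon, \emph{Un th\'eor\`eme du support pour la fibration de Hitchin}, Ann. Inst. Fourier 66 (2016).
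\bibitem[DHKSV]{DHKSV} B. Davison, L. Hennecart, T. Kinjo, O. Schiffmann and E. Vasserot, \emph{Hecke operators on symplectic surfaces and $\chi$-independence}, arXiv:2607.01355.
\bibitem[EGK]{EGK} E. Esteves, M. Gagn\'e and S. Kleiman, \emph{Autoduality of the compactified Jacobian}, J. London Math. Soc. 65 (2002).
\bibitem[FF]{FF} B. Feigin and E. Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A 7, Suppl. 1A (1992).
\bibitem[Ha]{Ha} J. Harris, \emph{On the Severi problem}, Invent. Math. 84 (1986).
\bibitem[HHR]{HHR} B. Hennion, J. Holstein and M. Robalo, \emph{Gluing invariants of Donaldson--Thomas type, Parts I and II}, preprints.
\bibitem[Ka]{Ka} D. Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008).
\bibitem[KK]{KK} T. Kinjo and N. Koseki, \emph{Cohomological $\chi$-independence for Higgs bundles and Gopakumar--Vafa invariants}, arXiv:2112.10053.
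\bibitem[KM]{KM} T. Kinjo and N. Masuda, \emph{Global critical chart for local Calabi--Yau threefolds}, arXiv:2112.10052.
\bibitem[LP]{LP} J. Le Potier, \emph{Faisceaux semi-stables de dimension 1 sur le plan projectif}, Rev. Roumaine Math. Pures Appl. 38 (1993).
\bibitem[Li]{Li} M. Li, \emph{Construction of the Poincar\'e sheaf on the stack of rank two Higgs bundles}, 2021.
\bibitem[LMP]{LMP} W. Lim, M. Moreira and W. Pi, \emph{Cohomological $\chi$-dependence of moduli of one-dimensional sheaves on $\mb P^2$}, Forum Math. Sigma 12 (2024).
\bibitem[MS]{MS} D. Maulik and J. Shen, \emph{Cohomological $\chi$-independence for moduli of one-dimensional sheaves and moduli of Higgs bundles}, Geom. Topol. 27 (2023).
\bibitem[MSY]{MSY} D. Maulik, J. Shen and Q. Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025).
\bibitem[MT]{MT} D. Maulik and Y. Toda, \emph{Gopakumar--Vafa invariants via vanishing cycles}, Invent. Math. 213 (2018).
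\bibitem[MRV]{MRV} M. Melo, A. Rapagnetta and F. Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians, II}, Geom. Topol. 23 (2019).
\bibitem[Mu1]{Mu1} S. Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. 18 (1978).
\bibitem[Mu2]{Mu2} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).
\bibitem[Ne]{Ne} A. Negu\c t, \emph{Hecke correspondences for smooth moduli spaces of sheaves}, Publ. Math. IH\'ES 135 (2022).
\bibitem[Or]{Or} D. Orlov, \emph{Matrix factorizations for nonaffine LG-models}, Math. Ann. 353 (2012).
\bibitem[Th]{Th} R. Thomas, \emph{A holomorphic Casson invariant for Calabi--Yau 3-folds, and bundles on K3 fibrations}, J. Differential Geom. 54 (2000).
\bibitem[To1]{To1} Y. Toda, \emph{The Dolbeault geometric Langlands-type conjecture for smooth surfaces}, arXiv:2611.33778.
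\bibitem[To2]{To2} Y. Toda, \emph{A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves}, arXiv:2602.09359.
\bibitem[To3]{To3} Y. Toda, \emph{The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus}, arXiv:2606.28878.
\bibitem[Tr]{Tr} R. Travkin, \emph{Quantum geometric Langlands correspondence in positive characteristic: the $\mathrm{GL}_N$ case}, Duke Math. J. 165 (2016).
\bibitem[Zh]{Zh} Y. Zhao, \emph{Moduli space of sheaves and categorified commutator of functors}, arXiv preprint, 2021.
\end{thebibliography}
\end{document}
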